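\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\crs}{cr}
\newcommand{\mysubsec}[1]{\subsection*{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Length-minimising sequences and Negami's conjecture]{Length-minimising sequences\\ and Negami's joint crossing conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Negami's conjecture: two graphs embedded in the same closed surface can be superimposed, by applying a homeomorphism to one of them, so that the number of crossings is at most an absolute constant times the product of their numbers of edges. Negami's own bound has a further factor equal to the genus. We obtain the same optimal estimate for two systems of disjoint curves on any compact surface, which settles the untangling problem of Matou\v sek, Sedgwick, Tancer and Wagner. The proof explores the surface by a length-minimising sequence of small subsurfaces. We bound the length spent per handle using non-backtracking walks between random basepoints. The resulting exponent $1/(3\log 2)$ is just below the value $1/2$ that the conjecture requires.
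\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}
Let $\Sigma$ be a closed connected surface of genus $g$, orientable or not, and let $G_1,G_2$ be finite graphs embedded in $\Sigma$. Write $E(G_i)$ for the set of edges of $G_i$ and $b_1(G_i)\leq |E(G_i)|$ for its first Betti number.

The \emph{joint crossing number} of the two embedded graphs is
\begin{equation*}
\crs(G_1,G_2):=\min_\phi |\phi(G_1)\cap G_2|,
\end{equation*}
where $\phi$ runs over the homeomorphisms of $\Sigma$ for which $\phi(G_1)$ and $G_2$ meet only in transverse crossings of edges.

Negami \cite{Neg} showed that $\crs(G_1,G_2)=O(g\, b_1(G_1)b_1(G_2))$, and conjectured that the factor $g$ can be removed. We prove his conjecture.

\begin{theorem}\label{thm: main}
There is an absolute constant $C$ such that, for every closed connected surface $\Sigma$ and all graphs $G_1,G_2$ embedded in $\Sigma$,
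\begin{equation*}
\crs(G_1,G_2)\leq C\, b_1(G_1)\,b_1(G_2)\leq C\,|E(G_1)|\,|E(G_2)|.
\end{equation*}
\end{theorem}

The order of magnitude is optimal. If $G_i$ consists of $k_i$ meridians and $k_i$ longitudes through a single vertex of a torus, then homology forces at least $2k_1k_2$ crossings. Our constant $C$ is very large, and we make no attempt to optimise it.

\mysubsec{Untangling systems of curves}
We deduce Theorem \ref{thm: main} from a statement on surfaces with boundary. A \emph{curve system} is a finite set of pairwise disjoint simple closed curves and properly embedded arcs.

\begin{theorem}\label{thm: curves}
There is an absolute constant $C$ with the following property. Let $\cA,\cB$ be curve systems without common endpoints on a compact connected surface $F$, orientable or not. Then there is a homeomorphism $\phi$ of $F$, fixing $\partial F$ pointwise, such that $\phi(\cA)$ and $\cB$ cross transversely in at most $C|\cA||\cB|$ points.
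\end{theorem}

This problem was studied by Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW}. They proved the bound $O(|\cA||\cB|)$ for planar $F$, a result that we use, and the bound $O((|\cA|+|\cB|)^4)$ in general.

\mysubsec{Strategy}
The essential case is that of two systems of arcs on a \emph{piece}, by which we mean a connected orientable surface with one boundary component. A \emph{splitting} of a piece is a family of disjoint pieces inside it which carry all of its genus. Given a system of arcs, the \emph{weight} of a subsurface is the number of arcs that the system induces on it.

Suppose that we have one splitting for $\cA$ and one for $\cB$, with the same list of $Q$ genera, and with weights $t_i|\cA|$ and $t_i'|\cB|$. We can move one splitting onto the other, use the planar theorem outside the pieces, and recurse inside them. This gives a bound independent of the genus provided that $Q$ is bounded and
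\begin{equation}\label{eq: target}
\sum_{i=1}^Q t_it_i'\leq \frac12 .
\end{equation}
We would therefore like to have relative weights $t_i$ well below $Q^{-1/2}$.

\mysubsec{Length-minimising sequences}
Our starting point is the notion of a length-minimising sequence, and in particular the \emph{exploring loops}, of Meriaz \cite{Mer}. There one repeatedly takes the shortest loop at a basepoint which has not yet been discovered. The loops are simple and disjoint away from the basepoint, and they fill a subsurface of known Euler characteristic whose boundary is at most twice as long as they are.

We use this greedy exploration with two changes. At each step we discover a whole piece of small genus, chosen to minimise the boundary length per handle, and we continue in its complement (Definition \ref{def: sequence}). To bound this minimum, we explore from many random basepoints at once. This leads to the following estimate, which is the core of the paper. Logarithms are natural unless a base is shown.

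\begin{theorem}\label{thm: short piece}
For every sufficiently large $q$ there is $g_0(q)$ such that the following holds. Every piece of genus $g\geq g_0(q)$ and weight at most $T$ contains a piece of some genus $1\leq h\leq g/q$ whose weight is at most
\begin{equation*}
0.482\,\frac hg\, T\log q .
\end{equation*}
\end{theorem}

Any constant larger than $1/(3\log 2)=0.4808\ldots$ would do in place of $0.482$. What matters is that it is less than $1/2$. By iterating the exploration, we put all but a small proportion of the genus into $O(Q)$ pieces of relative weight $O(Q^{-0.51})$. Sections \ref{sec: sequences} and \ref{sec: short piece} carry this out.

\mysubsec{Heavy pieces}
A greedy procedure leaves some pieces behind, and their weights are far too large for \eqref{eq: target}. We deal with them in two steps. A cruder but uniform splitting, constructed in Section \ref{sec: uniform}, ensures that even these heavy pieces gain a small power of $Q$. We also set aside, at the very beginning of the exploration, a supply of light pieces of relative weight close to $Q^{-1}$. We then match the heavy pieces for $\cA$ with the light pieces for $\cB$, and conversely.

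\mysubsec{Related works}
Joint crossing numbers were introduced in \cite{Neg}; see Fuladi--Hubard--de Mesmay \cite{FHM} for a corrected proof of Negami's bound in the non-orientable case. To our knowledge, its linear dependence on the genus had not been improved for general pairs of graphs. Archdeacon and Bonnington \cite{AB} treated the projective plane and the torus, and Richter and Salazar \cite{RS} studied embeddings of large representativity. Bounds for untangling curves were also obtained by Geelen--Huynh--Richter \cite{GHR}, for use in the theory of graph minors.

The conjecture was known when one of the graphs is a canonical system of loops, by Lazarus--Pocchiola--Vegter--Verroust \cite{LPVV} for orientable surfaces and by \cite{FHM} for non-orientable ones. Theorem \ref{thm: main} extends their bound $O(g|E(G)|)$ on the total number of crossings with a graph $G$ to systems of loops of every combinatorial type. Those papers also bound the crossings of each pair of edges, which we do not. That stronger question is related to the shortest path embeddings of Hubard--Kalu\v za--de Mesmay--Tancer \cite{HKMT}.

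Short decompositions of surfaces are also studied in Riemannian geometry. Balacheff--Parlier--Sabourau \cite{BPS} find short independent loops by repeatedly taking short cycles in an embedded graph. For the total length of pants decompositions, see the lower bound of Guth--Parlier--Young \cite{GPY} and the recent upper bound of Parlier \cite{Par}.

Several ideas in Section \ref{sec: short piece} come from graph theory. Averaging over non-backtracking walks follows Alon--Hoory--Linial \cite{AHL}, and the number $3\log 2$ is the constant in the minimal entropy theorem of Kapovich--Nagnibeda \cite{KN}. We use the discrete Cheeger inequality of Dodziuk \cite{Dod} and Mohar \cite{Moh}, and the deletion method of Erd\H os \cite{Erd}. Random centres were used to build minors by K\"uhn and Osthus \cite{KO}.

\mysubsec{Plan of the paper}
The remaining sections are arranged as follows.
\begin{itemize}
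\item[(i)] Section \ref{sec: prelims}: fixes terminology and collects elementary cutting lemmas.
\item[(ii)] Section \ref{sec: crossing}: states three splitting propositions and deduces Theorems \ref{thm: main} and \ref{thm: curves} from them.
\item[(iii)] Section \ref{sec: sequences}: introduces length-minimising sequences of pieces and proves the first two propositions, given Theorem \ref{thm: short piece}.
\item[(iv)] Section \ref{sec: short piece}: proves Theorem \ref{thm: short piece}.
\item[(v)] Section \ref{sec: uniform}: proves the third proposition.
\end{itemize}
Appendix \ref{app: nonorientable} reduces non-orientable surfaces to orientable ones.

\section{Preliminaries and definitions}\label{sec: prelims}
We work in the piecewise linear category. Surfaces are compact, and orientable unless stated otherwise. The genus $\gen(F)$ of a disconnected surface is the sum of the genera of its components. Homology has coefficients in $\F_2$. All constants implied by $O(\cdot)$ are absolute.

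\subsection{Arcs, lengths and pieces}
An \emph{arc system} is a curve system consisting of arcs. Fix an arc system $\cA$. All curves, graphs and subsurfaces are taken in general position with respect to it. The \emph{length} of a curve or graph $c$, and the \emph{weight} of a subsurface $F$, are
\begin{equation*}
\ell(c):=|c\cap\cA|,\qquad w(F):=\tfrac12\,\ell(\partial F).
\end{equation*}
Thus $w(F)$ is the number of arcs of the induced arc system $\cA\cap F$. The letter $T$ always denotes a positive real upper bound for a weight.

\begin{definition}[Pieces and splittings]
A \emph{piece} is a connected orientable surface with exactly one boundary component. A \emph{splitting} of a piece $S$ is a finite family of pairwise disjoint pieces in the interior of $S$ whose genera add up to $\gen(S)$.
\end{definition}

The complement of disjoint pieces $Y_i$ in $S$ is connected. It has genus $\gen(S)-\sum\gen(Y_i)$ and weight $w(S)+\sum w(Y_i)$. In particular, the complement of a splitting is planar. We discard discs from splittings. Replacing a member of a splitting by a splitting of that member gives a splitting again.

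\begin{lemma}[Free cuts]\label{lem: free cuts}
A connected surface $F$ with non-empty boundary can be cut along disjoint arcs of length zero into a piece of genus $\gen(F)$. In particular, the interior of $F$ contains a piece of genus $\gen(F)$ and weight $w(F)$.
\end{lemma}
\begin{proof}
Cutting along an arc between two different boundary components preserves connectedness and genus. So it suffices to find such an arc of length zero when $\partial F$ is disconnected. If an arc of $\cA$ joins two different boundary components, take a parallel copy. Otherwise different components of $\partial F$ lie in different components of $\partial F\cup\cA$. Since $F$ is connected, some complementary region is adjacent to two of the latter, hence to two components of $\partial F$. This region contains the required arc. For the last claim, remove a thin collar.
\end{proof}

\subsection{Spines}
A \emph{spine} of a surface is an embedded graph of which the surface is a regular neighbourhood.

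\begin{lemma}\label{lem: spine}
A connected surface $F$ with non-empty boundary, orientable or not, has a spine of length at most $w(F)$ with all degrees at most three. If $F$ is a piece of genus $g\geq1$, the spine can be taken trivalent, with $4g-2$ vertices and $6g-3$ edges.
\end{lemma}
\begin{proof}
Add auxiliary arcs to $\cA$ until all complementary regions are discs. The dual graph is a spine which crosses each arc once. Split its vertices of large degree inside the discs. In the second case, also prune leaves and suppress vertices of degree two.
\end{proof}

For a graph $H$ embedded in a piece, let $\gen(H)$ be the genus of its regular neighbourhood. This neighbourhood has weight $\ell(H)$. The number $2\gen(H)$ is the rank of the intersection form $\langle\cdot,\cdot\rangle$ on $H_1(H)$. It does not increase when we pass to a subgraph, and does not change when we contract a subtree.

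If $H$ has $v$ vertices, $e$ edges and girth at least $J$, then
\begin{equation}\label{eq: euler}
2\gen(H)\geq e-v-2e/J .
\end{equation}
This is clear for a tree. For any other connected graph, each boundary curve of the neighbourhood runs along at least $J$ edges, and \eqref{eq: euler} follows from Euler's formula. The general case follows by summing over components.

\begin{lemma}[Prescribed genera]\label{lem: prescribed}
Let $S$ be a piece of genus $g_1+\dots+g_k$, where $g_i\geq1$. Then $S$ has a splitting into pieces of genera $g_1,\dots,g_k$, each of weight at most $2w(S)$.
\end{lemma}
\begin{proof}
Suppose that the neighbourhood of a graph $H$ is a piece of genus $h\geq1$. Deleting an edge which is not a bridge leaves a connected graph whose neighbourhood has genus $h-1$ and two boundary curves. By connectedness, some edge has one of these curves on each side. Deleting it leaves a graph whose neighbourhood is a piece of genus $h-1$.

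Starting from the spine of Lemma \ref{lem: spine}, we obtain nested pieces $N_0\subset N_1\subset\dots\subset N_k$, where $N_i$ has genus $g_1+\dots+g_i$ and weight at most $w(S)$. Apply Lemma \ref{lem: free cuts} to the regions between consecutive ones.
\end{proof}

\subsection{Combs}
The next lemma will let us gather many boundary curves into few groups. Suppose that some boundary components of a surface are designated as \emph{holes}. A \emph{comb} is the union of a simple arc in the interior (possibly a point), some holes, and disjoint spokes of length zero, one joining each of these holes to the arc. The frontier of a regular neighbourhood of a comb is a single closed curve, at most twice as long as the comb.

\begin{lemma}\label{lem: combs}
Let $F$ be a connected surface whose holes have length at most $\lambda>0$. Then there are at most $1+4w(F)/\lambda$ disjoint combs, each of length at most $2\lambda$, which together contain all the holes.
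\end{lemma}
\begin{proof}
Cut $F$ into a piece by Lemma \ref{lem: free cuts}, and push the boundary of this piece slightly inwards. This gives a simple closed curve $\gamma$ of length $2w(F)$. Join each hole to $\gamma$ by a spoke of length zero across the collar.

Traverse $\gamma$ once. Let the position of a hole be the length of $\gamma$ up to its spoke plus the lengths of all earlier holes. Positions lie in $[0,4w(F)]$. For each integer $j$, form a comb from the holes with position in $[j\lambda,(j+1)\lambda)$, their spokes, and the part of $\gamma$ between the first and last of these spokes. Its length is at most $\lambda$ plus the length of its last hole.
\end{proof}

\subsection{The planar case and gluing}
For arc systems $\cA,\cB$ on $F$ without common endpoints, let $\crs_F(\cA,\cB)$ be the least number of transverse crossings of $\phi(\cA)$ and $\cB$, over homeomorphisms $\phi$ fixing $\partial F$ pointwise.

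\begin{theorem}[\cite{MSTW}]\label{thm: planar}
There is an absolute constant $C_0$ such that $\crs_F(\cA,\cB)\leq C_0|\cA||\cB|$ whenever $F$ is a sphere with any number of holes.
\end{theorem}

Let $c,c'$ be unions of disjoint simple closed curves in the interior of a surface $F$, orientable or not. Suppose that a homeomorphism $\phi_0$ fixing $\partial F$ pointwise takes $c$ to $c'$. After a small perturbation, $\phi_0(\cA)$ and $\cB$ meet $c'$ in different points. Homeomorphisms of the cut surface which fix its boundary pointwise descend to $F$, so
\begin{equation}\label{eq: gluing}
\crs_F(\cA,\cB)\leq\sum_{F'}\crs_{F'}\big(\phi_0(\cA)\cap F',\,\cB\cap F'\big),
\end{equation}
where $F'$ runs over the components of $F$ cut along $c'$.

\section{The joint crossing number}\label{sec: crossing}
Here we reduce the main theorems to three propositions, each of which concerns a single arc system.

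\subsection{Three ways of splitting}
The first proposition moves a small part of the genus into very light pieces, at a controlled cost to the rest.

\begin{proposition}\label{prop: light}
Let $0<\theta\leq10^{-3}$, let $q$ be sufficiently large in terms of $\theta$, and let $g$ be sufficiently large in terms of $q$. Then every piece of genus $g$ and weight at most $T$ has a splitting consisting of
\begin{itemize}
\item one piece of weight at most $q^{0.485\theta}\,T$, and
\item at most $q$ pieces of weight at most $q^{0.485\theta-1}\,T$, of total genus at least $\theta g$.
\end{itemize}
\end{proposition}

The second one passes the exponent $1/2$ on most of the genus.

\begin{proposition}\label{prop: typical}
For every $\theta\in(0,1)$ there is $B\geq 1$ such that, for all $Q\geq1$, every piece of genus $g$ and weight at most $T$ has a splitting into at most $BQ$ pieces of weight at most $BT$ with the following property. Apart from a subfamily of total genus at most $\theta g$, every piece has weight at most $BQ^{-0.51}T$ or genus at most $B$.
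\end{proposition}

The third one gains less, but on all except a bounded amount of the genus.

\begin{proposition}\label{prop: uniform}
There is an absolute integer $K\geq2$ such that every piece of weight at most $T$ has a splitting into at most $K$ pieces of weight at most $KT$, each of which has weight at most $T/2$ or genus at most $K$.
\end{proposition}

Propositions \ref{prop: light} and \ref{prop: typical} are proved in Section \ref{sec: sequences}, and Proposition \ref{prop: uniform} in Section \ref{sec: uniform}. We now combine them. Put
\begin{equation*}
\theta:=\min\Big\{10^{-3},\frac{\log 2}{200\log K}\Big\},
\end{equation*}
and let $B$ be the corresponding constant of Proposition \ref{prop: typical}.

\begin{lemma}\label{lem: four kinds}
For arbitrarily large $Q$ there is $M$ such that every piece of genus $g\geq M$ and weight at most $T$ has a splitting into at most $2BQ$ pieces of weight at most $MT$,each labelled as one of the following:
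\begin{itemize}
\item \emph{light}, of weight at most $Q^{-1+\theta/2}\,T$;
\item \emph{typical}, of weight at most $BQ^{-1/2-\theta/2}\,T$;
\item \emph{heavy}, of weight at most $BQ^{-3\theta/2}\,T$;
\item \emph{small}, of genus at most $M$.
\end{itemize}
The light pieces have total genus at least $\theta g$, and the heavy ones at most $\theta g$.
\end{lemma}
\begin{proof}
Take $Q=K^{100j}$ with $j$ large. Proposition \ref{prop: light} with $q=Q$ gives at most $Q$ light pieces, and one further piece of weight at most $Q^{\theta/2}T$.

Split this further piece by $j$ rounds of Proposition \ref{prop: uniform}, setting aside the pieces of genus at most $K$ as they appear. This yields at most $K^j=Q^{0.01}$ pieces. Those not set aside have weight at most $2^{-j}Q^{\theta/2}T\leq Q^{-3\theta/2}T$.

Split each of the latter by Proposition \ref{prop: typical}, with $Q^{0.99}$ in place of $Q$. Label the members of the exceptional subfamilies as heavy. Since $0.51\cdot0.99>1/2$, each remaining piece is typical or has bounded genus. There are at most $Q+BQ$ pieces in all.
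\end{proof}

\subsection{Proofs of the main theorems}
Let $\Phi(g)$ be the least constant such that $\crs_S(\cA,\cB)\leq\Phi(g)|\cA||\cB|$ for all pairs of arc systems on pieces $S$ of genus at most $g$.

\begin{proposition}\label{prop: bounded}
The function $\Phi$ is bounded.
\end{proposition}
\begin{proof}
We first check that $\Phi(g)$ is finite. By Lemma \ref{lem: prescribed}, a piece $S$ of genus $g$ splits into pieces of genus one and weight at most $2|\cA|$. Choosing a cycle in a spine of each, we get $g$ disjoint curves of total length at most $2g|\cA|$ with connected planar complement. Do the same for $\cB$. The two families differ by a homeomorphism fixing $\partial S$, so \eqref{eq: gluing} and Theorem \ref{thm: planar} give $\Phi(g)\leq C_0(2g+1)^2$.

Now fix $Q$ and $M$ as in Lemma \ref{lem: four kinds}, with $16B^3Q^{-\theta}\leq1/2$. Let $S$ have genus $g\geq M$, and apply that lemma to $\cA$ and to $\cB$. Represent each splitting by a partition of $[0,g]$ into intervals whose lengths are the genera of the pieces. For $\cA$, list the light pieces first and the heavy ones last. For $\cB$, list the heavy pieces first and the light ones last. Then every heavy interval of either partition is covered by light intervals of the other.

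The common refinement has $k\leq4BQ$ intervals. By Lemma \ref{lem: prescribed} we can refine both splittings accordingly, each new piece having at most twice the weight of the piece containing it. We obtain splittings $(Y_i)$ and $(Y_i')$ with $\gen(Y_i)=\gen(Y_i')$. Write $a_i$ for the $\cA$-weight of $Y_i$ and $b_i$ for the $\cB$-weight of $Y_i'$.

If neither $Y_i$ nor $Y_i'$ comes from a small piece, then
\begin{equation}\label{eq: product}
a_ib_i\leq4B^2Q^{-1-\theta}|\cA||\cB| .
\end{equation}
Indeed, either one comes from a heavy piece and the other from a light piece, or both come from pieces satisfying the typical bound. For the other indices, the genus is at most $M$ and $a_ib_i\leq4M^2|\cA||\cB|$.

By the classification of surfaces, some homeomorphism fixing $\partial S$ takes each $Y_i$ to $Y_i'$. The planar complements have weights at most $(1+2kM)|\cA|$ and $(1+2kM)|\cB|$. Hence \eqref{eq: gluing}, \eqref{eq: product} and Theorem \ref{thm: planar} give
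\begin{equation*}
\frac{\crs_S(\cA,\cB)}{|\cA||\cB|}\leq 16B^3Q^{-\theta}\,\Phi(g)+4kM^2\Phi(M)+C_0(1+2kM)^2\leq\frac12\Phi(g)+C_1,
\end{equation*}
with $C_1$ independent of $g$. As $\Phi$ is non-decreasing and finite, it follows that $\Phi(g)\leq\max\{\Phi(M),2C_1\}$ for all $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: curves}]
Put the two systems in general position. On each closed curve of either system, remove a small disc meeting no other curve. This turns the closed curves into arcs, and a homeomorphism fixing the new boundary extends over the discs. So we may assume that $\cA$ and $\cB$ are non-empty arc systems. By Lemma \ref{lem: nonorientable} we may also assume that $F$ is orientable.

Lemma \ref{lem: free cuts} gives a piece of genus $\gen(F)$ and $\cA$-weight $|\cA|$ in the interior of $F$. Its complement is planar, of weight $2|\cA|$. There is a similar piece for $\cB$, and a homeomorphism fixing $\partial F$ takes one to the other. By \eqref{eq: gluing},
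\begin{equation*}
\crs_F(\cA,\cB)\leq(\sup\Phi+4C_0)\,|\cA||\cB|.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Adding edges between different components, we can make $G_i$ connected without changing $b_1(G_i)$. Let the disc $D_i$ be a regular neighbourhood of a spanning tree of $G_i$. After an isotopy of $G_1$, we may assume that $D_1$ misses $G_2\cup D_2$ and that $D_2$ misses $G_1$. Outside the two discs, $G_i$ is a system of $b_1(G_i)$ arcs. Apply Theorem \ref{thm: curves} there, and extend the homeomorphism by the identity.
\end{proof}

\section{Length-minimising sequences}\label{sec: sequences}
Throughout this section we assume Theorem \ref{thm: short piece}.

\subsection{One exploration}
\begin{definition}[Length-minimising sequence of pieces]\label{def: sequence}
Let $q>1$ and let $S_0$ be a piece. Given a piece $S_k$ of genus $g_k\geq q$, choose a piece $Y_{k+1}$ in its interior which minimises $w(Y)/\gen(Y)$ subject to $1\leq\gen(Y)\leq g_k/q$. Let $S_{k+1}$ be the piece that Lemma \ref{lem: free cuts} provides in the complement of $Y_{k+1}$ in $S_k$. We call $Y_1,Y_2,\dots$ a \emph{length-minimising sequence at scale $q$}.
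\end{definition}

For each $k$, the pieces $Y_1,\dots,Y_k,S_k$ form a splitting of $S_0$, and
\begin{equation}\label{eq: step}
g_{k+1}=g_k-\gen(Y_{k+1}),\qquad w(S_{k+1})=w(S_k)+w(Y_{k+1}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop: light}]
Take a length-minimising sequence at scale $q$, and stop at the first $N$ with $g_N\leq(1-\theta)g$. For $g$ large, Theorem \ref{thm: short piece} applies at every step. With $a:=0.482\log q$, it gives
\begin{equation*}
w(S_{k+1})\leq w(S_k)\Big(1+a\,\frac{g_k-g_{k+1}}{g_k}\Big)\leq w(S_k)\Big(\frac{g_k}{g_{k+1}}\Big)^{a}.
\end{equation*}
We have $g_N\geq(1-\theta)(1-1/q)g$ and $\theta\leq 10^{-3}$. So, for $q$ large and all $k\leq N$,
\begin{equation*}
w(S_k)\leq T_*:=2q^{0.483\theta}\,T,\qquad w(Y_k)\leq aT_*/q .
\end{equation*}

It remains to gather the $Y_k$ into few pieces. By \eqref{eq: step}, the complement of $Y_1,\dots,Y_N,S_N$ has weight at most $2T_*$. Apply Lemma \ref{lem: combs} to it, with holes $\partial Y_k$ and $\lambda=2aT_*/q$. We get at most $1+4q/a\leq q$ combs. A regular neighbourhood of a comb, with the corresponding $Y_k$ glued back in, is a piece of weight at most $4aT_*/q$.

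Together with $S_N$, these pieces form the required splitting, because $4aT_*\leq q^{0.485\theta}T$ for $q$ large.
\end{proof}

\subsection{Iterated exploration}
\begin{proof}[Proof of Proposition \ref{prop: typical}]
Put $\sigma:=10^{-3}$. Fix $q$ such that $q^{0.005\sigma}\geq2$ and such that Proposition \ref{prop: light} applies, with $\sigma$ in place of $\theta$, to all pieces of genus at least some $g_*$.

We split repeatedly using that proposition. Each piece $Y$ carries two numbers $(t_Y,s_Y)$, starting from $(1,1)$. When a piece with numbers $(t,s)$ is split, the single first piece receives $(q^{0.485\sigma}t,\ s/2)$, and each of the others receives $(q^{0.485\sigma-1}t,\ s/(2q))$. Thus at all times
\begin{equation*}
w(Y)\leq t_YT,\qquad \sum_Y s_Y\leq1 .
\end{equation*}

Let $u_Y:=t_Ys_Y^{-0.51}$. In a split, this number is multiplied by $\alpha:=2^{0.51}q^{0.485\sigma}$ for the first piece and by $\beta:=\alpha q^{-0.49}$ for the others. By the choice of $q$,
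\begin{equation*}
(1-\sigma)\log\alpha+\sigma\log\beta=0.51\log2-0.005\,\sigma\log q<0 .
\end{equation*}
Hence $(1-\sigma)\alpha^\kappa+\sigma\beta^\kappa\leq1$ for some $\kappa>0$. The smaller factor $\beta$ applies to a proportion at least $\sigma$ of the genus, so every split preserves the inequality
\begin{equation}\label{eq: supermartingale}
\sum_Y\gen(Y)\,u_Y^\kappa\leq g .
\end{equation}

Put $U:=\theta^{-1/\kappa}$. We stop splitting a piece as soon as $s_Y\leq1/Q$, or $u_Y>U$, or $\gen(Y)<g_*$. Every final piece has $s_Y\geq1/(2qQ)$, so there are at most $2qQ$ of them. All satisfy $t_Y\leq u_Y\leq\alpha U$. By \eqref{eq: supermartingale}, those with $u_Y>U$ have total genus at most $\theta g$. Each of the others has $t_Y\leq UQ^{-0.51}$ or genus less than $g_*$. We may therefore take $B=\max\{2q,\alpha U,g_*\}$.
\end{proof}

\section{Short pieces of small genus}\label{sec: short piece}
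We now prove Theorem \ref{thm: short piece}. The idea is to choose basepoints with density about $1/q$ in a trivalent spine, and to join them by walks of about $\log_2q$ steps. If the spine has few short cycles, every two walks contribute one handle. Short cycles may slow the walks down. In compensation, a single walk crossing a short cycle already contributes a handle.

The argument has five parts.
\begin{itemize}
\item[(i)] Section \ref{subsec: efficient}: restates the theorem in terms of subgraphs of the spine.
\item[(ii)] Section \ref{subsec: sparse}: removes the short cycles.
\item[(iii)] Section \ref{subsec: walks}: shows that walks in the remaining graph spread out, and that many can be made to cross a short cycle.
\item[(iv)] Section \ref{subsec: sampling}: selects walks between random basepoints.
\item[(v)] Section \ref{subsec: handles}: counts the resulting handles.
\end{itemize}

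\subsection{Efficient subgraphs}\label{subsec: efficient}
We fix the absolute constants
\begin{equation*}
\eps:=10^{-4},\qquad W:=7/\eps,\qquad \eta:=\tfrac12\big(2^{\eps/4}-2^{-\eps/4}\big)^2,\qquad L:=6W/\eta,
\end{equation*}
and put
\begin{equation*}
r:=\Big\lceil\frac{\log_2q}{1-4\eps}\Big\rceil,\qquad t:=\lceil\sqrt r\,\rceil .
\end{equation*}
We take $q$ large, and then $g$ large in terms of $q$. The notation $o(1)$ refers to $q\to\infty$, uniformly over such $g$.

Let $S$ be a piece of genus $g$ and weight at most $T$, and let $\Gamma$ be the trivalent spine of Lemma \ref{lem: spine}. Give each edge the \emph{cost}
\begin{equation*}
\omega(e):=\eps+6g\,\ell(e)/T,
\end{equation*}
and extend $\omega$ additively to subgraphs and walks. Then $\omega(\Gamma)\leq6(1+\eps)g$, and a subgraph $H$ has at most $\omega(H)/\eps$ edges.

\begin{definition}
A subgraph $H\subseteq\Gamma$ is \emph{efficient} if
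\begin{equation*}
\gen(H)\geq1,\qquad \omega(H)\leq2(1+12\eps)\,r\gen(H),\qquad \omega(H)\leq\eps g/q .
\end{equation*}
\end{definition}

\begin{proposition}\label{prop: efficient}
The spine $\Gamma$ has an efficient subgraph.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: short piece}]
Cost and genus are additive over components, so there is a connected efficient subgraph $H$. Its genus $h$ is at most its number of edges, hence at most $g/q$. By Lemma \ref{lem: free cuts}, its regular neighbourhood contains a piece of genus $h$ and weight
\begin{equation*}
\ell(H)\leq\frac T{6g}\,\omega(H)\leq\frac{1+12\eps+o(1)}{3(1-4\eps)\log2}\cdot\frac hg\,T\log q\leq0.482\,\frac hg\,T\log q .\qedhere
\end{equation*}
\end{proof}

To prove Proposition \ref{prop: efficient}, \emph{we assume for the rest of this section that $\Gamma$ has no efficient subgraph}.

\subsection{A locally sparse graph}\label{subsec: sparse}
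Call a simple cycle of $\Gamma$ \emph{short} if its cost is at most $L$. Let $Z\subseteq H_1(\Gamma)$ be the span of the short cycles, and let $m:=\dim Z$. Two short cycles with non-zero intersection number would form an efficient subgraph. Since the intersection form is non-degenerate on $H_1(\Gamma)=H_1(S)$, we conclude that
\begin{equation}\label{eq: isotropic}
Z\subseteq Z^\perp,\qquad m\leq g .
\end{equation}

For a set of vertices $U$ in a graph, let $\partial U$ be the set of edges with exactly one endpoint in $U$. When we suppress a vertex of degree two, we add the costs of its edges.

\begin{lemma}\label{lem: sparse}
Some subgraph of $\Gamma$ is a subdivision of a simple trivalent graph $\Lambda$, possibly disconnected, with the following properties.
\begin{itemize}
\item[(i)] All edges of $\Lambda$ cost at most $W$. The number $n$ of its vertices satisfies $n\geq4g-2m-2-2\eps g$ and $g\leq n\leq4g$.
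\item[(ii)] $\dim\big(H_1(\Lambda)\cap Z^\perp\big)\leq2g-2m$.
\item[(iii)] Every set $U$ of at most $8^r$ vertices of $\Lambda$ has $|\partial U|\geq(1-2\eta)|U|$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $m$ edges whose coefficients form a system of coordinates on $Z$, and delete them. The remaining graph $\Gamma_1$ satisfies $H_1(\Gamma)=Z\oplus H_1(\Gamma_1)$, so it has no short cycle. By \eqref{eq: isotropic}, we have $Z^\perp=Z\oplus(H_1(\Gamma_1)\cap Z^\perp)$. Thus (ii) holds for every subgraph of $\Gamma_1$.

Call the number of edges minus the number of vertices the \emph{excess} of a graph. That of $\Gamma_1$ is $2g-1-m$. Apply the following operations for as long as possible: delete a vertex of degree at most one or a component which is a circle; suppress a vertex of degree two; delete an edge of cost greater than $W$. Only the last one decreases the excess. It does so by one, and occurs at most $\omega(\Gamma)/W\leq\eps g$ times. The final graph $\Lambda$ is trivalent, with excess $n/2$, which gives (i). Its girth exceeds $L/W=6/\eta$, so it is simple.

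Suppose that $U$ violates (iii). The subgraph $H$ induced on $U$ then has between $(1+\eta)|U|$ and $3|U|/2$ edges. By \eqref{eq: euler}, $\gen(H)\geq\eta|U|/4$, so
\begin{equation*}
\omega(H)\leq3W|U|/2\leq L\gen(H).
\end{equation*}
As $L\leq r$ and $g$ is large in terms of $q$, this makes $H$ efficient, contrary to our assumption.
\end{proof}

From now on, walks and distances are taken in $\Lambda$, and distances count edges.

\subsection{Non-backtracking walks}\label{subsec: walks}
Give each non-backtracking walk of $j\geq1$ steps the \emph{mass} $1/(3\cdot2^{j-1})$. Those which are at a given vertex at a given time have total mass one, and the mass of a walk is the total mass of its extensions by any fixed numbers of steps at either end. Let $\pi_j(x,y)=\pi_j(y,x)$ be the mass of those going from $x$ to $y$.

\begin{lemma}\label{lem: spread}
For $1\leq j\leq r$ and every vertex $x$,
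\begin{equation*}
\sum_y\pi_j(x,y)^2=O\big(2^{-(1-\eps)j}\big).
\end{equation*}
In particular, $\pi_j(x,y)=O(2^{-j/3})$ for all $x,y$.
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix of the ball of radius $r$ about $x$, which has at most $8^r$ vertices. Let $f$ be a real function supported in this ball with $\|f\|_2=1$, and put $\rho:=f^{\mathsf T}Af$. Applying Lemma \ref{lem: sparse}(iii) to the superlevel sets of $f^2$, and then Cauchy--Schwarz, we get
\begin{equation*}
1-2\eta\leq\sum_{uv\in E(\Lambda)}|f(u)^2-f(v)^2|\leq\sqrt{(3-\rho)(3+\rho)} .
\end{equation*}
Hence $\|A\|^2\leq8+4\eta=2\big(2^{\eps/4}+2^{-\eps/4}\big)^2$.

The non-backtracking walks of $j\leq r$ steps from $x$ are counted by the vector $p_j(A)\delta_x$, where $p_1=X$, $p_2=X^2-3$, and $p_{j+1}=Xp_j-2p_{j-1}$ for $j\geq2$. In terms of the Chebyshev polynomials of the second kind, with $U_{-1}=0$,
\begin{equation*}
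p_j(X)=2^{j/2}\,U_j\big(X/\sqrt8\big)-2^{j/2-1}\,U_{j-2}\big(X/\sqrt8\big).
\end{equation*}
On the spectrum of $A$ we have $|U_j(X/\sqrt8)|\leq(j+1)2^{\eps j/4}$. Therefore $\|p_j(A)\delta_x\|_2^2=O(2^{(1+\eps)j})$, as required.
\end{proof}

For a set of edges $\xi$ and a walk or cycle $P$, write $\xi(P)\in\F_2$ for the parity of the number of steps of $P$ along $\xi$.

\begin{lemma}\label{lem: crossing}
There is a set $V$ of vertices of $\Lambda$ with
\begin{equation}\label{eq: compensation}
n+|V|\geq4(1-3\eps)g,
\end{equation}
such that every $u\in V$ comes with the following data.
\begin{itemize}
\item[(i)] A short cycle $c_u$ of $\Gamma$, and a set $\xi_u$ of $O(1)$ edges of $\Lambda$, such that $\langle c_u,z\rangle=\xi_u(z)$ for all $z\in H_1(\Lambda)$.
\item[(ii)] For each $i\in\F_2$, a walk $R_{u,i}$ of $O(1)$ steps from $u$ to a vertex $u_i$, with $\xi_u(R_{u,i})=i$. The non-backtracking walks of $t$ steps from $u_i$ which avoid $\xi_u$ have mass at least $1/2$.
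\end{itemize}
\end{lemma}
\begin{proof}
A short cycle $c$, pushed slightly to one side, crosses $\Gamma$ at most $L/\eps$ times. So the functional $\langle c,\cdot\rangle$ on $H_1(\Lambda)$ is represented by a set of at most $L/\eps$ edges. Choose such a set $\xi^c$ of minimal size. It contains no non-empty edge cut, since a cut meets every cycle evenly. Thus deleting $\xi^c$ disconnects no component of $\Lambda$.

Let $V_j$ be the set of vertices within distance $j$ of an edge of some $\xi^c$. The sets $\partial V_j$ are disjoint, and $\Lambda$ has at most $6g$ edges. So we can choose $V=V_j$ with $j<1/\eps$ and $|\partial V|\leq6\eps g$.

The subgraph induced on the complement of $V$ has excess $(n-|V|-|\partial V|)/2$, and its cycles lie in $Z^\perp$. The excess is at most the first Betti number, so Lemma \ref{lem: sparse}(ii) gives $n-|V|\leq4g-4m+6\eps g$. By Lemma \ref{lem: sparse}(i),
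\begin{equation*}
n+|V|=2n-(n-|V|)\geq4g-4-10\eps g,
\end{equation*}
which proves \eqref{eq: compensation}.

For $u\in V$, choose $c_u$ such that $\xi_u:=\xi^{c_u}$ has an edge within distance $1/\eps$ of $u$. By Lemma \ref{lem: spread} there is an absolute $d$ with the following property: from a vertex at distance at least $d$ from $\xi_u$, the non-backtracking walks of $t$ steps which reach $\xi_u$ have mass $O(\sum_{j\geq d}2^{-j/3})\leq1/2$.

To construct $R_{u,i}$, walk from $u$ to the nearest edge of $\xi_u$, and traverse that edge if $i=1$. Then follow a shortest path in $\Lambda-\xi_u$ to a vertex at distance at least $d$ from $\xi_u$. Only $O(1)$ vertices are closer than this, while the components of $\Lambda-\xi_u$ have more than $8^r$ vertices by Lemma \ref{lem: sparse}(iii). So this last path exists and has $O(1)$ steps.
\end{proof}

\subsection{Random basepoints}\label{subsec: sampling}
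Put $p:=2^{-(1-3\eps)r}$. A family of walks defines an abstract graph, its \emph{endpoint graph}, whose vertices are the endpoints of the walks and which has one edge for each walk.

\begin{lemma}\label{lem: sampling}
Let $\cF$ be a finite family of walks in $\Lambda$, each with two distinct endpoints, equipped with a measure $\mu$ and a relation ``$P'$ obstructs $P$''. Suppose that:
\begin{itemize}
\item[(a)] $\mu(\cF)\geq\eps n/20$;
\item[(b)] the walks with one given endpoint have measure $O(1)$, and those with two given endpoints have measure $O(2^{-(1-2\eps)r})$;
\item[(c)] the walks obstructing a given $P$ have measure $O(r^2)$, and those among them which share an endpoint with $P$ have measure $o(1)$.
\end{itemize}
Then $\cF$ contains $e:=\lceil2pn/\eps\rceil$ walks, none obstructing another, whose endpoint graph has at most $\eps e$ vertices and girth greater than $1/\eps$.
\end{lemma}
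\begin{proof}
Put $J:=80/\eps^2$. Declare each vertex to be a basepoint independently with probability $p$. Then select each walk $P$ joining two basepoints independently with probability $J\mu(P)/p$, which is $O(2^{-\eps r})$ by (b). The expected number of selected walks is $Jp\mu(\cF)\geq4pn/\eps$.

Condition on a given walk $P$ being selected. We claim that each of the following three events has probability $o(1)$.

\emph{The walk $P$ lies on a cycle of at most $1/\eps$ edges in the endpoint graph of the selected walks.} For $2\leq j\leq1/\eps$, a cycle with $j$ edges through $P$ needs $j-2$ further basepoints and $j-1$ further walks. By (b), the expected number of such cycles is
\begin{equation*}
O\big(p^{j-2}(J/p)^{j-1}2^{-(1-2\eps)r}\big)=O(2^{-\eps r}).
\end{equation*}

\emph{Another selected walk obstructs $P$.} Walks with the same two endpoints as $P$ were treated in the case $j=2$. A walk $P'$ is selected with probability $J\mu(P')$ if it shares exactly one endpoint with $P$, and $Jp\mu(P')$ if it shares none. By (c), the expected number of such obstructing walks is $o(1)+O(pr^2)=o(1)$.

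\emph{There are more than $2pn$ basepoints.} Chebyshev's inequality applies, since $n\geq g$ is large in terms of $p$.

Call a selected walk good if none of these events occurs. The expected number of good walks is at least $2pn/\eps$. So some outcome has at least $e$ good walks, and any $e$ of them will do.
\end{proof}

\subsection{Counting handles}\label{subsec: handles}
\begin{proof}[Proof of Proposition \ref{prop: efficient}]
For a non-backtracking walk $P$ of $r$ steps, put $\nu(P):=2$ if $P$ starts in $V$, and $\nu(P):=1$ otherwise. At each step, the mass is uniformly distributed over the edges. Integrating against the mass and using \eqref{eq: compensation}, we find
\begin{equation*}
\int\omega(P)=\frac23\,r\,\omega(\Lambda)\leq4(1+\eps)gr,\qquad \int\nu(P)=n+|V|\geq4(1-3\eps)g .
\end{equation*}
Call $P$ \emph{cheap} if $\omega(P)\leq(1+6\eps)\,r\,\nu(P)$. The other walks contribute at most $4g(1+\eps)/(1+6\eps)\leq4(1-4\eps)g$ to the second integral. So the cheap walks have mass at least $2\eps g\geq\eps n/2$.

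Discard the walks whose endpoints $x,y$ satisfy $\pi_r(x,y)>2^{-(1-2\eps)r}$. By Lemma \ref{lem: spread} they have mass $O(2^{-\eps r}n)$. Among the remaining cheap walks, either those starting outside $V$ or those starting in $V$ have mass at least $\eps n/5$.

In each case we will construct a subgraph $H$ of cost at most $3re$, with $e$ as in Lemma \ref{lem: sampling}. Such a subgraph satisfies the last condition for efficiency, because
\begin{equation*}
3re=O\big(r2^{-(1-3\eps)r}g\big)\leq\eps\,2^{-(1-4\eps)r}g\leq\eps g/q .
\end{equation*}

\medskip\noindent\emph{Case 1: the walks starting outside $V$ have mass at least $\eps n/5$.}
The \emph{end} of a walk at an endpoint $x$ is its portion within $r/3$ steps of that endpoint. Discard the walks whose two ends have a common vertex. They contain a closed subwalk of at least $r/3$ steps, so by Lemma \ref{lem: spread} their mass is $O(r^22^{-r/9}n)$. Let $\cF$ be the remaining family, with $\mu$ given by the mass. Conditions (a) and (b) hold.

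Say that $P'$ obstructs $P$ if $P'$ visits a vertex of $P$ at some time which does not belong to an end of $P'$ at a common endpoint. The walks meeting $P$ have mass at most $(r+1)^2$. An obstructing walk which shares an endpoint with $P$ meets $P$ more than $r/3$ steps away from that endpoint. Such walks have mass $O(r^22^{-r/9})$, so (c) holds.

Let $H$ be the union of the $e$ walks given by Lemma \ref{lem: sampling}, and let $\cE$ be their endpoint graph. For a vertex $x$ of $\cE$, let $D_x$ be the union of all the ends at $x$, which is connected. Two chosen walks share at most one endpoint, and meet only in their ends at that endpoint. The subgraphs $D_x$ are therefore disjoint. Moreover, a chosen walk from $x$ to $y$ contains a path from $D_x$ to $D_y$ whose interior lies in no $D_z$ and on no other chosen walk.

Hence $\cE$ is obtained from a subgraph of $H$ by contracting trees. Applying \eqref{eq: euler} to the resulting embedding of $\cE$, we get
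\begin{equation*}
2\gen(H)\geq(1-3\eps)e,\qquad\text{while}\qquad \omega(H)\leq(1+6\eps)re .
\end{equation*}
So $H$ is efficient.

\medskip\noindent\emph{Case 2: the walks starting in $V$ have mass at least $\eps n/5$.}
Let $P_1$ be one of these walks, from $u\in V$ to $x$, and put $i:=1+\xi_u(P_1)$. Let $P_2$ be a non-backtracking walk of $t$ steps from $u_i$ to a vertex $y$ which avoids $\xi_u$. Writing $\bar P_1$ for the reversal of $P_1$, form the walk
\begin{equation*}
P:=\bar P_1\cdot R_{u,i}\cdot P_2
\end{equation*}
from $x$ to $y$. It satisfies $\xi_u(P)=1$. We call $P_1,P_2$ its \emph{legs}, regard them as part of its data, and let $\mu(P)$ be the product of their masses. The total measure is at least $\eps n/10$.

Every vertex lies on only $O(1)$ of the walks $R_{u,i}$. This gives (b), in view of the bound $\pi_r(u,x)\leq2^{-(1-2\eps)r}$. It also shows that the walks visiting a given vertex have measure $O(r)$.

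Discard $P$ if $x=y$, or if $x$ or $y$ is within distance $t/6$ of $\xi_u$. There are $O(2^{t/6})$ vertices within that distance. So, by (b) and Lemma \ref{lem: spread}, we lose measure $O(2^{-t/6}n)$. The remaining family $\cF$ satisfies (a).

Say that $P'$ obstructs $P$ if it uses an edge of the set $\xi_u$ attached to $P$. To prove (c), fix vertices $z,v$ at distance at least $t/6$, and consider the walks with endpoint $z$ which visit $v$. Those for which the leg ending at $z$ visits $v$ have measure $O(\sum_{j\geq t/6}2^{-j/3})$. For the others, the connecting walk or the opposite leg visits $v$. The choices of these two parts have total mass $O(r)$, and for each choice the legs ending at $z$ have mass $O(2^{-t/3})$. Both contributions are $o(1)$, so (c) holds.

Let $P^1,\dots,P^e$ be the walks given by Lemma \ref{lem: sampling}, with attached short cycles $c_j$ and edge sets $\xi_j$. Then $\xi_j(P^k)=\delta_{jk}$. Let $H\subseteq\Gamma$ be the union of all these walks and cycles. For $q$ large,
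\begin{equation*}
\omega(H)\leq e\big(2(1+6\eps)r+O(t)\big)\leq2(1+7\eps)re .
\end{equation*}

Choose a spanning forest of the endpoint graph, and let $I$ index the walks outside it, so that $|I|\geq(1-\eps)e$. Closing up $P^k$ through the forest gives, for $k\in I$, a class $z_k\in H_1(H)\cap H_1(\Lambda)$. By Lemma \ref{lem: crossing}(i) and \eqref{eq: isotropic},
\begin{equation*}
\langle c_j,z_k\rangle=\delta_{jk},\qquad\langle c_j,c_k\rangle=0\qquad(j,k\in I).
\end{equation*}
The intersection matrix of these $2|I|$ classes is invertible. Hence $\gen(H)\geq(1-\eps)e$, and $H$ is efficient.

\medskip
Both cases contradict our assumption, which proves the proposition.
\end{proof}

\section{A uniform splitting}\label{sec: uniform}
It remains to prove Proposition \ref{prop: uniform}. We first cut the surface into regions of small weight. This may destroy many handles, and we then recover almost all of them using combs.

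\subsection{Cutting in two}
\begin{lemma}\label{lem: halving}
Let $F$ be a surface of weight $w$, possibly disconnected. By cutting along at most six arcs and some simple closed curves, of total length at most $w$, and discarding at most one disc, we can divide $F$ into two possibly disconnected surfaces of weight at most $5w/6$ each.
\end{lemma}
\begin{proof}
If $w$ is odd, remove a thin strip around one arc of $\cA$, by two cuts of length zero. So we may assume that $w$ is even.

List the $2w$ endpoints of the arcs by going round the boundary components one after another, and divide the list into four equal consecutive blocks. Up to exchanging the colours, there are three ways to colour two blocks black and two white. Each arc has endpoints of different colours in at most two of them. We can thus choose a colouring with $b\leq2w/3$ bichromatic arcs. There are then $(w-b)/2$ arcs with two black endpoints, and as many with two white endpoints.

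The black blocks span a subset of $\partial F$ consisting of whole circles and at most four intervals. Take a thin regular neighbourhood of the union of this subset and the arcs with two black endpoints. Its frontier consists of closed curves and at most four arcs. The frontier crosses each bichromatic arc once, and no other arc of $\cA$. Each of its two sides has weight $(w-b)/2+b\leq5w/6$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: uniform}}
\begin{proof}
Let $S$ be a piece of genus $g$ and weight at most $T$, and put $\lambda:=T/16$. Apply Lemma \ref{lem: halving} for twenty rounds. The resulting components have total weight $O(T)$, and each has weight at most $(5/6)^{20}T\leq\lambda/2$. Inside each, choose a piece $Y_i$ of the same genus and weight, by Lemma \ref{lem: free cuts}.

Consider the cuts one at a time, and let $c_1,\dots,c_m$ be the closed curves which did not separate their component when they were cut. Each of them lowers the total genus by one, and the other closed curves preserve it. Each of the $O(1)$ arcs lowers it by at most one. Hence
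\begin{equation}\label{eq: genus count}
\sum_i\gen(Y_i)+m\geq g-O(1).
\end{equation}
The $c_j$ are disjoint and have total length $O(T)$. We drop from the list the $O(1)$ of them that are longer than $\lambda$, which preserves \eqref{eq: genus count}. Each $c_j$ is crossed exactly once by some closed curve missing all earlier cuts. So the $c_j$ are independent in $H_1(S)$, and their union does not separate $S$.

Remove from $S$ the interiors of the $Y_i$ and of thin annuli $A_j$ around the $c_j$. What is left is a connected surface $F$ of weight $O(T)$. Its new boundary components, which we take as holes, have length at most $\lambda$. Lemma \ref{lem: combs} distributes them among $O(1)$ combs of length at most $2\lambda$.

We use unordered pairs of combs as colours. The annulus $A_j$ and its two holes get the colour $\{a,b\}$ if these holes belong to the combs $a$ and $b$, where $a=b$ is allowed. The piece $Y_i$ and its hole get the colour $\{a,a\}$ if this hole belongs to $a$.

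Fix a comb and order the colours which occur in it. Let $N_k$ be a regular neighbourhood in $F$ of the subcomb consisting of the whole arc together with the spokes and holes of the first $k$ colours. Choose these neighbourhoods nested, $N_0\subset N_1\subset\cdots$, with disjoint frontiers. Each frontier has length at most $4\lambda$. The region between $N_{k-1}$ and $N_k$ is connected and planar, and is bounded by two frontiers and by the holes of the $k$-th colour.

For each colour, take its one or two regions and glue back the annuli and pieces of that colour. This gives $O(1)$ connected subsurfaces of $S$ with disjoint interiors. Each is bounded by at most four frontiers, so has weight at most $8\lambda=T/2$. Every $Y_i$ contributes its genus to one of them. Every $A_j$ contributes one handle, except for one annulus in each colour $\{a,b\}$ with $a\neq b$, which serves to connect the two regions. By \eqref{eq: genus count}, their total genus is at least $g-O(1)$.

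By Lemma \ref{lem: free cuts}, each of these subsurfaces contains a piece of the same genus and weight. The complement of these pieces has genus $O(1)$ and weight $O(T)$. Applying Lemma \ref{lem: free cuts} to it gives the last piece of the splitting.
\end{proof}

\appendix
\section{Non-orientable surfaces}\label{app: nonorientable}
The idea of cutting along a short orienting curve is due to \cite{MSTW}. We include a proof of the version that we need.

\begin{lemma}\label{lem: nonorientable}
Suppose that $\crs_F(\cA,\cB)\leq C|\cA||\cB|$ for all arc systems on connected orientable surfaces with non-empty boundary. Then the same holds on connected non-orientable surfaces with non-empty boundary, with $9C$ in place of $C$.
\end{lemma}
\begin{proof}
Let $F$ be non-orientable, and orient a collar of $\partial F$. The obstruction to extending this orientation is a class in $H^1(F,\partial F)$. Its Lefschetz dual is a non-zero class $\alpha\in H_1(F)$.

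We first represent $\alpha$ by a simple closed curve $c$ of length at most $2|\cA|$. In the spine of Lemma \ref{lem: spine}, the class $\alpha$ is represented by a union $E_0$ of disjoint cycles. Add a minimal set of edges $E_1$ which makes it connected. As all degrees are at most three, $E_1$ is a union of disjoint trees which meet $E_0$ exactly in their leaves. Thicken each tree to a disc meeting $E_0$ in short intervals at the leaves, and add the boundaries of these discs to $E_0$ modulo $2$, one at a time. By minimality, each addition merges distinct curves into one. The result is a single curve $c$ in the class $\alpha$, with $\ell(c)\leq\ell(E_0)+2\ell(E_1)\leq2|\cA|$. Let $c'$ be the corresponding curve for $\cB$.

The orientation of the collar extends over $F\setminus c$, and reverses across $c$. The curve does not separate, since otherwise reversing the orientation on one side would orient $F$. The surface cut along $c$ has one or two new boundary circles, and the Euler characteristic determines which. The regluing map is a free involution of the circle in the first case. In the second, it is a homeomorphism between the two circles preserving their boundary orientations.

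The same description applies to $c'$. By the classification of surfaces, a homeomorphism of $F$ fixing $\partial F$ pointwise therefore takes $c$ to $c'$. After cutting, the two systems have at most $3|\cA|$ and $3|\cB|$ arcs, and \eqref{eq: gluing} completes the proof.
\end{proof}

\begin{thebibliography}{MSTW16}

\bibitem[AHL02]{AHL} N.~Alon, S.~Hoory and N.~Linial. The Moore bound for irregular graphs. \emph{Graphs Combin.} \textbf{18}, 53--57 (2002).

\bibitem[AB01]{AB} D.~Archdeacon and C.~P.~Bonnington. Two maps on one surface. \emph{J. Graph Theory} \textbf{36}, 198--216 (2001).

\bibitem[BPS12]{BPS} F.~Balacheff, H.~Parlier and S.~Sabourau. Short loop decompositions of surfaces and the geometry of Jacobians. \emph{Geom. Funct. Anal.} \textbf{22}, 37--73 (2012).

\bibitem[Dod84]{Dod} J.~Dodziuk. Difference equations, isoperimetric inequality and transience of certain random walks. \emph{Trans. Amer. Math. Soc.} \textbf{284}, 787--794 (1984).

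\bibitem[Erd59]{Erd} P.~Erd\H os. Graph theory and probability. \emph{Canad. J. Math.} \textbf{11}, 34--38 (1959).

\bibitem[FHM22]{FHM} N.~Fuladi, A.~Hubard and A.~de Mesmay. Short topological decompositions of non-orientable surfaces. \emph{Proc. 38th Symposium on Computational Geometry} (2022).

\bibitem[GHR18]{GHR} J.~Geelen, T.~Huynh and R.~B.~Richter. Explicit bounds for graph minors. \emph{J. Combin. Theory Ser. B} \textbf{132}, 80--106 (2018).

\bibitem[GPY11]{GPY} L.~Guth, H.~Parlier and R.~Young. Pants decompositions of random surfaces. \emph{Geom. Funct. Anal.} \textbf{21}, 1069--1090 (2011).

\bibitem[HKMT17]{HKMT} A.~Hubard, V.~Kalu\v za, A.~de Mesmay and M.~Tancer. Shortest path embeddings of graphs on surfaces. \emph{Discrete Comput. Geom.} \textbf{58}, 921--945 (2017).

\bibitem[KN07]{KN} I.~Kapovich and T.~Nagnibeda. The Patterson--Sullivan embedding and minimal volume entropy for outer space. \emph{Geom. Funct. Anal.} \textbf{17}, 1201--1236 (2007).

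\bibitem[KO03]{KO} D.~K\"uhn and D.~Osthus. Minors in graphs of large girth. \emph{Random Structures Algorithms} \textbf{22}, 213--225 (2003).

\bibitem[LPVV01]{LPVV} F.~Lazarus, M.~Pocchiola, G.~Vegter and A.~Verroust. Computing a canonical polygonal schema of an orientable triangulated surface. \emph{Proc. 17th Symposium on Computational Geometry}, 80--89 (2001).

\bibitem[MSTW16]{MSTW} J.~Matou\v sek, E.~Sedgwick, M.~Tancer and U.~Wagner. Untangling two systems of noncrossing curves. \emph{Israel J. Math.} \textbf{212}, 37--79 (2016).

\bibitem[Mer26]{Mer} D.~Meriaz. Local Weyl law and length-minimising loops on hyperbolic surfaces. arXiv:2607.24060 (2026).

\bibitem[Moh88]{Moh} B.~Mohar. Isoperimetric inequalities, growth, and the spectrum of graphs. \emph{Linear Algebra Appl.} \textbf{103}, 119--131 (1988).

\bibitem[Neg01]{Neg} S.~Negami. Crossing numbers of graph embedding pairs on closed surfaces. \emph{J. Graph Theory} \textbf{36}, 8--23 (2001).

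\bibitem[Par26]{Par} H.~Parlier. The full length of short pants. arXiv:2611.12473 (2026).

\bibitem[RS05]{RS} R.~B.~Richter and G.~Salazar. Two maps with large representativity on one surface. \emph{J. Graph Theory} \textbf{50}, 234--245 (2005).

\end{thebibliography}
\end{document}
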